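\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}

\title[The center of mass as a barycenter]{The center of mass of an isolated system\\ as a barycenter, and the sharp decay rate\\ for its existence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every asymptotically flat three-manifold with non-zero mass is foliated near infinity by spheres of constant mean curvature (CMC). So far, the center of this foliation has been identified only for metrics with an asymptotic symmetry. We describe it without such an assumption. The Witten spinor distributes the ADM-mass over the manifold, with a density that is non-negative if the scalar curvature is. We prove that, in harmonic coordinates, the center of each leaf is the barycenter of the enclosed mass, up to an error controlled by the tail of the distribution. This gives a coordinate-free existence criterion and a volume formula for the center of mass. We also find the decay order $\tau$ at which a conjecture of Cederbaum-Sakovich breaks down. If the energy density has finite first moment and all derivatives of the data decay with order $\tau>\frac34$, then the center converges in a suitable chart. For every $\tau\in(\frac12,\frac34]$ there are vacuum data for which it diverges in every chart. For $\tau<\frac12$, the foliation itself can fail to exist.
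\end{abstract}
\maketitle

\section*{Introduction}

In 1996, Huisken-Yau proposed to locate an isolated gravitating system by the spheres of constant mean curvature (CMC) which surround it \cite{HY}. For metrics asymptotic to the Schwarzschild metric of positive mass, they constructed a foliation by such spheres and defined the center of mass as the limit of the coordinate centers of its leaves. After work of Metzger \cite{Met} and Huang \cite{Hu2}, Nerz showed that the foliation needs no symmetry at all \cite{Ner}. It exists as soon as $g-\delta=O_2(|y|^{-\tau})$ in some chart $y$ with $\tau>\frac12$, the scalar curvature $R$ decays slightly faster than $|y|^{-3}$, and the mass $m$ is not zero. Eichmair-Koerber extended this to higher dimensions \cite{EK}. Cederbaum-Sakovich extended it to general initial data sets, using spheres of constant spacetime mean curvature (STCMC) \cite{CS}.

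Much less is known about the center of the foliation. It converges, and agrees with the ADM-center of Regge-Teitelboim \cite{RT} and Beig-\'O\,Murchadha \cite{BO}, if the metric is asymptotically invariant under $y\mapsto-y$ \cite{Hu2,Ner,EK}. For metrics asymptotic to the Schwarzschild metric, it converges if and only if the first moment of $R$ does, and this can fail \cite{CN,CT}. Avalos found conditions on the Cotton tensor and on $R$ which make a metric asymptotically Schwarzschild and its ADM-center convergent \cite{Av}. All these results rest on a reflection or rotation symmetry at infinity. This is a real restriction, see the survey \cite{CM}. Cederbaum-Sakovich conjectured that their coordinate expression for the center converges without any symmetry if the energy density has a finite first moment \cite[Conj.~7.9]{CS}. Some choice of chart is unavoidable here. There are vacuum examples whose center diverges in a given chart \cite{Hu3}, and even in the Schwarzschild metric a change $y\mapsto y+\zeta(|y|)$ can destroy convergence. The weakest form of the conjecture thus asks for \emph{some} asymptotically flat chart in which the centers of the leaves converge.

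In this paper, we show that the center of the CMC-foliation obeys Newton's formula, once the energy of the gravitational field is counted correctly. Let $\psi$ be the Witten spinor, let $U:=|\psi|^{1/2}$, and let $T$ be the symmetric trace-free tensor which forms the conformally covariant part of $\nabla\psi$. The measure
\[
 \mu:=\frac1{16\pi}\,\bigl(R+4|T|^2\bigr)\,U\,dV
\]
is defined without coordinates, has total mass $m$, and is non-negative if $R\ge0$. Let $x$ be harmonic coordinates, which are unique up to a Euclidean motion. Our main result (Theorem \ref{barycenter}) states that, for every $\tau>\frac12$ and without any symmetry, the center of the leaf $\Sigma_\sigma$ of mean curvature $2/\sigma$ satisfies
\[
 \fint_{\Sigma_\sigma}x\,dA=\frac1m\int_{\{|x|<\sigma\}}x\,d\mu+\text{error},
\]
where the error is controlled by the tail of $|T|^2$. In particular, if $R\ge0$ and $\mu$ has a finite first moment, then the center of mass exists and equals
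\[
 \frac1m\int_Mx\,d\mu
\]
(Corollary \ref{existence}). So the condition of Cederbaum-Sakovich becomes sufficient, in canonical coordinates, when it is imposed on matter and field together. We also prove that the barycenter of $\mu$ is the ADM-center whenever the Regge-Teitelboim conditions hold (Theorem \ref{ADM}).

We then decide what remains true if only the matter is controlled. For initial data sets all of whose derivatives decay with order $\tau>\frac34$, the weakest form of the conjecture holds (Theorem \ref{above}). For $\tau\le\frac34$ it is false: there are complete scalar-flat metrics on $\R^3$ whose CMC-center diverges in every asymptotically flat chart (Theorem \ref{below}). For $\tau<\frac12$, the same construction gives scalar-flat metrics without any asymptotically round and concentric CMC-foliation (Theorem \ref{nofoliation}). This confirms the expectation in \cite{Ner} that the exponent $\frac12$ in the existence theorem cannot be lowered.

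The positive results come from one exact identity (Proposition \ref{balancing}). It equates the first moment of $\mu$ inside a surface with the first moment of the mean curvature of the surface, up to a boundary term which is quadratic and contains no normal derivatives. Several of the tools are classical. Mass densities built from $\psi$ go back to Witten \cite{Wi}, and the use of $|\psi|^{1/2}$ to Hijazi \cite{Hij}. The frame which we attach to $\psi$ is Nester's special orthonormal frame, which has been used to localize energy \cite{Nes,DM,NT}. To our knowledge, the first moment of such a density has not been identified with the center of mass before. The relation between the ADM-center and the mean curvature of coordinate spheres is due to Huang \cite{Hu1}, and Section \ref{sec:charts} uses a Lyapunov-Schmidt reduction as in \cite{EK}. Our counterexamples iterate the idea, found in \cite{HSW}, of moving the center by a distant perturbation.

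\section*{Structure of the paper}
Section \ref{sec:notation} contains the definitions and the known results which we use. We introduce $\mu$ in Section \ref{sec:mass} and derive the balancing formula in Section \ref{sec:balancing}. In Section \ref{sec:center}, we identify the CMC- and the ADM-center with the barycenter of $\mu$. The thresholds $\frac34$ and $\frac12$ are treated in Sections \ref{sec:charts} and \ref{sec:slow}. The appendices contain an estimate for first order functionals and the construction of the examples.

\section{Assumptions and notation}\label{sec:notation}

We write $f=O_k(|y|^{-s})$ if $|\partial^jf|\le C|y|^{-s-j}$ for all $j\le k$. The symbol $O_\infty$ means that this holds for every $k$, and $O_{k,\alpha}$ includes the corresponding H\"older bound for a fixed $\alpha\in(0,1)$. The measures $dV$ and $dA$ are induced by $g$, and $dA_e$ is the Euclidean area. We denote by $\nu$ the outer unit normal of a closed surface, and by $H$ its mean curvature, which is positive for Euclidean spheres. Points of the unit sphere $\Sph\subset\R^3$ are called $\omega$, and $d\omega$ is its area measure. Constants may depend on the manifold and on the charts, but never on the radius $\sigma$.

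\begin{definition}[Asymptotic flatness]
Let $\tau\in(\frac12,1)$ and $\ve:=\tau-\frac12$. Let $(M,g)$ be a smooth, complete, connected three-manifold without boundary, and let $y$ be a chart mapping the complement of a compact set onto the exterior of a ball in $\R^3$. We call $(M,g,y)$ \emph{asymptotically flat of order $\tau$} if
\[
 h_{ij}:=g_{ij}-\delta_{ij}=O_2(|y|^{-\tau}),\qquad R=O(|y|^{-3-\ve}).
\]
Its mass is $m:=\lim_{\sigma\to\infty}\frac1{16\pi}\int_{|y|=\sigma}(\diver h-d\tr h)(\omega)\,dA_e$, where $\omega=y/|y|$ and the operations are Euclidean.
\end{definition}

Faster decay is included by lowering $\tau$. The following is \cite[Thms~3.1--3.3, Prop.~2.4]{Ner}. See also \cite{CS}, where some details of the proof are corrected.

\begin{theorem}[The CMC-foliation]\label{foliation}
Let $(M,g,y)$ be asymptotically flat of order $\tau$ with $m\ne0$. The complement of a compact set is foliated by spheres $\Sigma_\sigma$, $\sigma>\sigma_0$, with $H\equiv2/\sigma$, and
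\begin{equation}\label{leaves}
 y(\Sigma_\sigma)=\{z+\sigma(1+f(\omega))\,\omega:\omega\in\Sph\},\quad |z|\le C\sigma^{1-\ve},\quad\|f\|_{C^2}\le C\sigma^{-\tau}.
\end{equation}
Conversely, given $C$, every surface of the form \eqref{leaves} with $H\equiv2/\sigma$ equals $\Sigma_\sigma$ if $\sigma$ is large.
\end{theorem}

\begin{definition}[Centers of mass, Regge-Teitelboim conditions]
Let $m\neq0$. The \emph{CMC-center} in the chart $y$ is $\lim_{\sigma\to\infty}\fint_{\Sigma_\sigma}y\,dA$, and the \emph{ADM-center} is $\lim_{\sigma\to\infty}C_\sigma$, where
\[
 C^a_\sigma:=\frac1{16\pi m}\int_{|y|=\sigma}\Bigl(y^a(\diver h-d\tr h)(\omega)-h(\omega,\partial_a)+\omega^a\tr h\Bigr)dA_e,
\]
provided that these limits exist. The \emph{Regge-Teitelboim conditions} are
\begin{equation}\label{RT}
 g_{ij}(y)-g_{ij}(-y)=O_2(|y|^{-1-\tau}),\qquad R(y)-R(-y)=O(|y|^{-4-\ve}).
\end{equation}
\end{definition}

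Some authors average over the leaves with $dA_e$ instead of $dA$. Our results hold for both conventions, as we indicate in the proofs.

We use the following standard facts on weighted spaces, see \cite{Ba,LP,PT}. Here $D$ is the Dirac operator.
\begin{enumerate}
\item[(E1)] Let $v=O(|y|^a)$ with $a<1$ be a function on the end. If $\Delta v=O_{0,\alpha}(|y|^{-2-\tau})$, then $v=c+O_2(|y|^{-\tau})$. If $\Delta v=O(|y|^{-3-\ve})$, then $v=c+c'|y|^{-1}+O_1(|y|^{-1-\ve})$.
\item[(E2)] If a spinor $\varphi$ on the end tends to zero and $D\varphi=O_{0,\alpha}(|y|^{-1-s})$ with $0<s<2$, then $\varphi=O_{1,\alpha}(|y|^{-s})$.
\item[(E3)] There is a map $x:M\to\R^3$ with harmonic components and $x-y=O_{2,\alpha}(|y|^{1-\tau})$. Every harmonic function of at most linear growth is an affine function of $x$.
\end{enumerate}
We call $x$ \emph{harmonic coordinates} and put $r:=|x|$. By (E3), they are unique up to a Euclidean motion. Hence, if $y'$ is a second chart, of order $\tau'$, then
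\begin{equation}\label{charts}
 y'=Ay+O_2\bigl(|y|^{1-\min\{\tau,\tau'\}}\bigr)\qquad\text{for some }A\in O(3).
\end{equation}
In particular, the large leaves $\Sigma_\sigma$ do not depend on the chart.

In Sections \ref{sec:mass}--\ref{sec:center}, we assume that $M$ is oriented, that a spin structure is fixed, and that for some $\kappa\in[0,1)$
\begin{equation}\label{P}
 -\frac14\int_MR\,\phi^2\,dV\le\kappa\int_M|\nabla\phi|^2\,dV\qquad\text{for all }\phi\in C^\infty_c(M).
\end{equation}
The main case is $R\ge0$.

\begin{remark}[Arbitrary ends]\label{ends}
These assumptions do not restrict the end. Let $\chi$ be a cut-off function vanishing on $[0,1]$ and equal to $1$ on $[2,\infty)$. The metric $\delta+\chi(|y|/\rho)\,h$ on $\R^3$ has $|R|\le C\rho^{-\tau}|y|^{-2}$, so it satisfies \eqref{P} for large $\rho$ by Hardy's inequality. After this change of the interior, our results apply to every asymptotically flat end, for instance to the exterior of black holes.
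\end{remark}

\section{The mass distribution}\label{sec:mass}

In an oriented orthonormal frame, a spinor is a quaternion, and a tangent vector acts on it by left multiplication with the corresponding imaginary quaternion. Thus $X\cdot Y\cdot\psi=-g(X,Y)\psi+(X\times Y)\cdot\psi$. Right multiplication by a quaternion is globally defined, parallel, and commutes with this action. On the end, we use the frame obtained from $\partial/\partial y^i$ by the Gram-Schmidt process.

The Lichnerowicz formula, Kato's inequality and \eqref{P} give $\int|D\varphi|^2\ge(1-\kappa)\int|\nabla\varphi|^2$ for compactly supported spinors. Witten's argument \cite{Wi,PT,Ba} therefore yields a unique spinor $\psi$ with
\begin{equation}\label{witten}
 D\psi=0,\quad\psi-1=O_{1,\alpha}(|y|^{-\tau}),\quad\text{and}\quad\lim_{\sigma\to\infty}\int_{|y|=\sigma}\partial_\nu|\psi|^2\,dA=8\pi m.
\end{equation}
A change of the chart multiplies $\psi$ from the right by a unit quaternion.

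\begin{definition}[Mass distribution]
Let $U:=|\psi|^{1/2}$. On $\{\psi\ne0\}$, put $u:=\log U$ and define an endomorphism $B$ of $TM$ and an orthonormal frame $e_1,e_2,e_3$ by
\[
 \nabla_X\psi=2\,du(X)\,\psi+B(X)\cdot\psi,\qquad e_a\cdot\psi=\psi\,i_a,
\]
where $i_1,i_2,i_3$ are the imaginary units. Let $\theta^a$ be the dual coframe and let $T$ be the symmetric part of $B$. The \emph{mass distribution} is the measure
\[
 \mu:=\frac1{16\pi}(R+4|T|^2)\,U\,dV,
\]
with density zero on $\{\psi=0\}$.
\end{definition}

The functions $U$ and $|T|$ do not depend on the chart. For a metric $w^4\delta$ on $\R^3$ with $w\to1$, we have $\psi=w^{-2}$ and $T=0$, and $\mu=-\frac1{2\pi}\Delta_\delta w\,dy$ is the Newtonian source of $w$.

\begin{lemma}[Structure equations]\label{structure}
On $\{\psi\ne0\}$, we have
\[
 8\Delta U=(R+4|T|^2)U,\qquad\diver e_a=-4e_a(u),\qquad|d\theta^a+2\,du\wedge\theta^a|\le C|T|.
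\]
If $\Omega$ is a compact smooth domain and $\psi\neq0$ on $\partial\Omega$, then
\begin{equation}\label{flux}
 \int_{\partial\Omega}U^4g(e_a,\nu)\,dA=0.
\end{equation}
\end{lemma}
\begin{proof}
Write $B(X)=T(X)+X\times W$ with a vector $W$. Then $\sum_ae_a\times B(e_a)=-2W$, so $D\psi=(2\nabla u-2W-\tr T)\cdot\psi$. Hence $\tr T=0$ and $W=\nabla u$, and $|\nabla\psi|^2=U^4(6|du|^2+|T|^2)$. The first equation now follows from $\frac12\Delta U^4=|\nabla\psi|^2+\frac14RU^4$.

Differentiating $e_a\cdot\psi=\psi\,i_a$ gives $\nabla_Xe_a=2B(X)\times e_a$, that is,
\[
 \nabla_Xe_a=2\,T(X)\times e_a+2\,\theta^a(X)\nabla u-2\,e_a(u)X.
\]
Since $T$ is symmetric, the trace of this identity is the second equation. Its antisymmetric part gives the estimate for $d\theta^a$. Finally, $U^4e_a$ is quadratic in $\psi$. So it is smooth on $M$ and vanishes to second order on $\{\psi=0\}$. It is therefore divergence-free on $M$, which proves \eqref{flux}.
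\end{proof}

\begin{proposition}[Newtonian potential]\label{potential}
We have $\Delta U=2\pi\mu$ in the sense of distributions on $M$, and $\mu(M)=m$. Furthermore,
\begin{equation}\label{U}
 U=1-\frac m{2r}+O_1(r^{-1-\ve}),\qquad T=O(r^{-1-\tau}).
\end{equation}
\end{proposition}
\begin{proof}
For regular values $s>0$ of $U$, we have $\Delta(U-s)_+\ge1_{\{U>s\}}\Delta U$. Letting $s\to0$ shows that $8\Delta U-RU$ is a non-negative Radon measure. If $\psi(p)=0$, then $U\le C\rho^{1/2}$ on $B_{2\rho}(p)$. Testing with a cut-off function, we see that the measure of $B_\rho(p)$ is at most $C\rho^{3/2}$. The compact set $\{\psi=0\}$ has Hausdorff dimension at most one \cite{Bar}, so it is a null set for this measure. With Lemma \ref{structure}, this proves $\Delta U=2\pi\mu$.

The bound for $T$ follows from \eqref{witten}. Thus $\Delta U=O(|y|^{-3-\ve})$, and (E1) gives $U=1+c'|y|^{-1}+O_1(|y|^{-1-\ve})$. The limit in \eqref{witten} shows that $c'=-m/2$, and the divergence theorem gives $\mu(M)=m$. By (E3), we may replace $|y|$ by $r$.
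\end{proof}

On the end, write $\theta^a=\Theta^a_i\,dx^i$ and $\Theta=I+b$. By \eqref{witten} and (E3), $b=O_1(r^{-\tau})$. We now show that $T$ controls the difference between $b$ and its value for the Schwarzschild metric. We measure the tail of $T$ by
\begin{equation}\label{e}
 e(\sigma):=\sigma\int_M\min\Bigl\{1,\frac{r^2}{\sigma^2}\Bigr\}\,|T|^2U\,dV.
\end{equation}

\begin{lemma}[Asymptotics of the frame]\label{frame}
Let $b_0(x):=\frac m{2r}\bigl(3I-r^{-2}x\otimes x\bigr)$. For large $\sigma$,
\[
 \fint_{\{\sigma/2<r<2\sigma\}}\Bigl(|b-b_0|^2+\sigma^2|\partial(b-b_0)|^2\Bigr)dx\le C\,\frac{e(\sigma)+\sigma^{-2\ve}}{\sigma^2}.
\]
\end{lemma}
\begin{proof}
Consider the rows $b^a=\theta^a-dx^a$ as one-forms. Since $x^a$ is harmonic, Lemma \ref{structure} and \eqref{U} give
\[
 db^a=m\,d(r^{-1})\wedge dx^a+O(|T|+r^{-2-\ve}),\qquad\diver b^a=2m\,\partial_a(r^{-1})+O(r^{-2-\ve}).
\]
We may take the divergence to be Euclidean, because this changes it by $O(r^{-1-2\tau})$. The forms $b_0^a=\frac mr\,dx^a+\frac m2\,d(x^a/r)$ satisfy these equations without error terms.

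Let $\beta$ be $b^a-b_0^a$, cut off so that it is defined on $\R^3$, and put $F:=|\diver\beta|+|\curl\beta|$. Then $F\le C|T|+C(1+r)^{-2-\ve}$, where $T$ is replaced by zero on a fixed ball. Since $\beta=O_1(r^{-\tau})$, the Biot-Savart formula gives
\[
 |\beta(x)|\le C\int\frac{F(x')}{|x-x'|^2}\,dx'.
\]
Let $x\in A:=\{\sigma/4<r<4\sigma\}$. The term $(1+r)^{-2-\ve}$ contributes $O(\sigma^{-1-\ve})$. By the Cauchy-Schwarz inequality, the contributions of $T$ from $\{r<\sigma/8\}$ and $\{r>8\sigma\}$ are bounded by multiples of
\[
 \sigma^{-2}\int_{\{r<\sigma/8\}}|T|\le C\,\frac{\sqrt{e(\sigma)}}\sigma\qquad\text{and}\qquad\int_{\{r>8\sigma\}}\frac{|T|}{r^2}\le C\,\frac{\sqrt{e(\sigma)}}\sigma.
\]
On the remaining annulus, $\int|T|^2\le Ce(\sigma)/\sigma$. By Young's inequality, its contribution has $L^2(A)$-norm at most $C\sqrt{\sigma e(\sigma)}$. This proves the bound for $\fint_A|\beta|^2$. The bound for the derivative follows from $\int|\partial\gamma|^2=\int|\diver\gamma|^2+|\curl\gamma|^2$, where $\gamma$ is $\beta$ times a cut-off function supported in $A$.
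\end{proof}

\section{The balancing formula}\label{sec:balancing}

Let $\Sigma=\partial\Omega$ be a surface in the end which is parametrized by $\Sph$. Let $z\in\R^3$ and $\sigma>0$. We regard $X:=(x-z)/\sigma$, $b=\Theta-I$ and $v:=U-1$ as functions on $\Sph$ and collect them in
\[
 q:=\bigl(X-\omega,\ d(X-\omega),\ b,\ v\bigr).
\]
Any tuple of this form, built from arbitrary functions $X,b,v$ on $\Sph$, is called a \emph{configuration}. Configurations form a linear space. We only consider those with $\|q\|_{C^1}\le c_0$, where $c_0$ is a small universal constant, and we write $\|q\|$ for the norm in $H^{1/2}(\Sph)$. The \emph{reflected configuration} $q^*$ is built from $-X(-\omega)$, $b(-\omega)$ and $v(-\omega)$.

A configuration determines the $\R^3$-valued one-form $\vartheta:=\Theta\,dX$ on $\Sph$, and a metric $\gamma_{IJ}:=\vartheta_I\cdot\vartheta_J$ with area element $dA_\gamma$. Let $n$ be the unit vector near $\omega$ which is orthogonal to the image of $\vartheta$, and let $H_0:=\gamma^{IJ}\vartheta_I\cdot\partial_Jn$. We define
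\begin{equation}\label{Phi}
 \Phi(q):=\int_{\Sph}\Bigl(\frac U4(H_0-2)X-(U-1)\,\Theta^{-1}n+\frac14U^4n\Bigr)dA_\gamma\in\R^3.
\end{equation}

\begin{proposition}[Balancing formula]\label{balancing}
If $q$ is the configuration of $\Sigma=\partial\Omega$, then
\begin{equation}\label{bal}
 2\pi\int_\Omega(x-z)\,d\mu=\sigma^2\,\Phi(q)-\frac14\int_\Sigma\Bigl(H-\frac2\sigma\Bigr)U\,(x-z)\,dA.
\end{equation}
For all configurations $q$ and $p$, we have
\begin{equation}\label{quadratic}
 \Phi(q^*)=-\Phi(q),\qquad|\Phi(q)-\Phi(p)|\le C\,(\|q\|+\|p\|)\,\|q-p\|.
\end{equation}
\end{proposition}
\begin{proof}
On $\Sigma$, we have $\theta=\sigma\vartheta$, $dA=\sigma^2dA_\gamma$, $\nu=n^ae_a$ and $\partial_\nu x=\Theta^{-1}n$. Since the frame is orthonormal, $n^ag(\nabla_\nu e_a,\nu)=0$. So Lemma \ref{structure} gives
\begin{equation}\label{H}
 H=\diver_\Sigma(n^ae_a)=\frac{H_0}\sigma+n^a\diver e_a=\frac{H_0}\sigma-4\,\frac{\partial_\nu U}U.
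\end{equation}
By Proposition \ref{potential} and Green's identity,
\[
 2\pi\int_\Omega(x-z)\,d\mu=\int_\Sigma\bigl((x-z)\,\partial_\nu U-(U-1)\,\partial_\nu x\bigr)dA.
\]
We eliminate $\partial_\nu U$ by \eqref{H} and add $\frac14\int_\Sigma U^4n\,dA$, which vanishes by \eqref{flux}. This gives \eqref{bal}.

Under $q\mapsto q^*$, the quantities $H_0$ and $dA_\gamma$ are pulled back by the antipodal map, while $X$ and $n$ are pulled back and change their sign. Hence $\Phi(q^*)=-\Phi(q)$.

The integrand of \eqref{Phi} is a smooth function of $(\omega,q,\nabla q)$ which is affine in $\nabla q$. By Lemma \ref{taylor}, it remains to show that the derivative of $\Phi$ at $q=0$ vanishes. Tangential variations of $X$ do not contribute, since $\Phi=0$ for every reparametrization of the unit sphere with $b=0$ and $v=0$. So let $X=(1+f)\omega$. Let $\tr_Sb:=\tr b-\omega\cdot b\omega$, and let $\zeta(b)$ be the tangential part of $b^{\mathrm T}\omega$. For an orthonormal tangent frame $t_I$, we have $\vartheta_I=(1+f)t_I+(\partial_If)\,\omega+b\,t_I$ to first order. Therefore, up to errors of size $O(\|q\|_{C^1}^2)$,
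\begin{equation}\label{linear}
\begin{gathered}
 n=\omega-\nabla f-\zeta(b),\qquad dA_\gamma=(1+2f+\tr_Sb)\,d\omega,\\
 H_0=2-(\Delta+2)f-\tr_Sb-\diver\zeta(b),
\end{gathered}
\end{equation}
where the differential operators are those of $\Sph$. We use the identities
\[
 \int\omega\,(\Delta+2)f=0,\qquad\int\omega\diver\zeta=-\int\zeta,\qquad\int\nabla f=2\int f\omega.
\]
They show that the linear parts of the three terms in \eqref{Phi} are
\[
 \frac14\int\bigl(\zeta(b)-\omega\tr_Sb\bigr),\qquad-\int v\,\omega,\qquad\frac14\int\bigl(4v\,\omega-\zeta(b)+\omega\tr_Sb\bigr).
\]
Their sum is zero.
\end{proof}

\section{The center of mass}\label{sec:center}

In this section, $(M,g,y)$ is asymptotically flat of order $\tau$, satisfies \eqref{P}, and has mass $m\ne0$. We compare
\[
 z_\sigma:=\fint_{\Sigma_\sigma}x\,dA\qquad\text{and}\qquad Z_\sigma:=\frac1m\int_{\{r<\sigma\}}x\,d\mu.
\]
If $\lim_{\sigma\to\infty}Z_\sigma$ exists, we call it the \emph{barycenter} of $\mu$. We first state the results.

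\begin{theorem}[Barycenter law]\label{barycenter}
For all large $\sigma$, with $e(\sigma)$ as in \eqref{e},
\[
 |z_\sigma-Z_\sigma|\le C\Bigl(e(\sigma)+\sqrt{e(\sigma)}+\sigma^{-\ve}\bigl(1+|Z_\sigma|\bigr)\Bigr).
\]
\end{theorem}

\begin{corollary}[Existence and value of the CMC-center]\label{existence}
Suppose that
\begin{equation}\label{tail}
 \sigma\int_{\{r>\sigma\}}|T|^2U\,dV\to0\qquad\text{as }\sigma\to\infty.
\end{equation}
Then the CMC-center exists in harmonic coordinates if and only if the barycenter of $\mu$ exists, and in this case they are equal. In particular, if $R\ge0$ and $\int_Mr\,d\mu<\infty$, then the CMC-center exists and equals $\frac1m\int_Mx\,d\mu$.
\end{corollary}

\begin{theorem}[The ADM-center is the barycenter]\label{ADM}
Suppose that the Regge-Teitelboim conditions \eqref{RT} hold. After a translation of $x$, we have $x(y)+x(-y)\to0$. With this normalization, the barycenter of $\mu$ exists and equals the ADM-center.
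\end{theorem}

Under \eqref{RT}, the ADM-center is the CMC-center in the chart $y$ \cite{Hu2,Ner}, so all three notions agree. Condition \eqref{tail} is not assumed in Theorem \ref{ADM}, and we do not claim that it is necessary for the existence of the center.

\begin{remark}[Asymptotically Schwarzschild metrics]
Let $g=w^4\hat g$ on the end, where $w\to1$ and $\hat g-\delta=O_2(|y|^{-1-s})$ for some $s\in(0,1)$. Then $w^2\psi$ is a harmonic spinor for $\hat g$, so $w^2\psi-1=O_1(|y|^{-1-s})$ by (E2). A conformal change only rescales the symmetric part of $B$. Hence $T=O(|y|^{-2-s})$, and Corollary \ref{existence} reduces to the criterion on the first moment of $R$ known from \cite{CN,CT}. In general, \eqref{tail} does not require any pointwise improvement over \eqref{U}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{barycenter}]
Put $z:=z_\sigma$ and $\eta:=\sigma^{-1}(\sqrt{e(\sigma)}+\sigma^{-\ve})$. By \eqref{leaves} and (E3), we can parametrize the leaf by $x=z+\sigma(1+f)\omega$, where $|z|\le C\sigma^{1-\ve}$ and $\|f\|_{C^2}\le C\sigma^{-\tau}$. Its configuration satisfies $\|q\|_{C^1}\le C\sigma^{-\tau}$, so the errors in \eqref{linear} are $O(\sigma^{-1-2\ve})$. We compare $q$ with the configuration $q_0$ built from
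\[
 X=\Bigl(1-\frac{5m}{2\sigma}\Bigr)\omega,\qquad b=b_0(\sigma\omega),\qquad v=-\frac m{2\sigma},
\]
and claim that $\|q-q_0\|\le C\eta$.

The rescaled leaf $\Sigma_\sigma/\sigma$ is $C^2$-close to the unit sphere. So the trace theorem and Lemma \ref{frame} bound the $H^{1/2}$-norm of $b-b_0(x)$ on it by $C\eta$. Since $x=\sigma\omega+O(\sigma^{1-\ve})$ in $C^1(\Sph)$, the functions $b_0(x)-b_0(\sigma\omega)$ and $v+\frac m{2\sigma}$ are $O(\sigma^{-1-\ve})$ in $C^1(\Sph)$. For $b_1:=b-b_0(\sigma\omega)$, we get
\[
 \|b_1\|+\Bigl\|v+\frac m{2\sigma}\Bigr\|\le C\eta.
\]
As $H=2/\sigma$, equations \eqref{H} and \eqref{U} give $H_0=2+2m/\sigma+O(\sigma^{-1-\ve})$. We have $\tr_Sb_0(\sigma\omega)=3m/\sigma$ and $\zeta(b_0(\sigma\omega))=0$. Thus \eqref{linear} shows that $f_1:=f+\frac{5m}{2\sigma}$ satisfies
\[
 (\Delta+2)f_1=-\tr_Sb_1-\diver\zeta(b_1)+O(\sigma^{-1-\ve}).
\]
The right hand side is $O(\eta)$ in $H^{-1/2}(\Sph)$. The kernel of $\Delta+2$ is controlled by the choice of $z$. Indeed, $\int X\,dA_\gamma=0$ and \eqref{linear} give
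\[
 3\int f_1\,\omega\,d\omega=-\int\omega\tr_Sb_1\,d\omega+O(\sigma^{-1-2\ve})=O(\eta).
\]
Hence $\|f_1\|_{H^{3/2}}\le C\eta$, which proves the claim.

Since $q_0^*=q_0$, we have $\Phi(q_0)=0$. Moreover, $\|q_0\|\le C/\sigma$. So Proposition \ref{balancing}, applied to the region $\Omega$ enclosed by $\Sigma_\sigma$, yields
\[
 \Bigl|\int_\Omega(x-z)\,d\mu\Bigr|\le C\sigma^2(\sigma^{-1}+\eta)\,\eta\le C\bigl(e(\sigma)+\sqrt{e(\sigma)}+\sigma^{-\ve}\bigr).
\]
The density of $\mu$ is $O(r^{-3-\ve})$, so $\mu(\Omega)=m+O(\sigma^{-\ve})$. The symmetric difference of $\Omega$ and $\{r<\sigma\}$ has volume at most
\[
 C\sigma^3\|f\|_{L^1}+C\sigma^2|z|\le C\sigma^2\bigl(1+\sqrt{e(\sigma)}+|z|\bigr).
\]
Therefore $|\int_\Omega x\,d\mu-mZ_\sigma|\le C\sigma^{-\ve}(1+\sqrt{e(\sigma)}+|z|)$. Altogether,
\[
 |z-Z_\sigma|\le C\bigl(e(\sigma)+\sqrt{e(\sigma)}+\sigma^{-\ve}(1+|z|)\bigr).
\]
We use $|z|\le|Z_\sigma|+|z-Z_\sigma|$ and absorb the last term.

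Finally, $dA/dA_e=1+3m/\sigma+\tr_Sb_1+O(\sigma^{-2\tau})$ in the chart $x$. So averaging with $dA_e$ changes $z_\sigma$ only by $O(\sigma\eta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{existence}]
By Fubini's theorem, $e(\sigma)$ is twice the mean value over $(0,\sigma)$ of the function in \eqref{tail}. So $e(\sigma)\to0$. By Theorem \ref{barycenter}, each of $z_\sigma$ and $Z_\sigma$ is bounded if the other is, and then their difference tends to zero. If $R\ge0$, then $|T|^2U\,dV\le4\pi\mu$, so a finite first moment implies \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ADM}]
We first transfer the parity of $g$ to $x$ and $\psi$. On the end, put $g^*_{ij}(y):=g_{ij}(-y)$, $x^*(y):=-x(-y)$ and $\psi^*(y):=\psi(-y)$. Then $x^*$ and $\psi^*$ are harmonic for $g^*$. By \eqref{RT}, both
\[
 \Delta_g(x-x^*)=(\Delta_{g^*}-\Delta_g)x^*\qquad\text{and}\qquad D_g(\psi-\psi^*)=(D_{g^*}-D_g)\psi^*
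\]
are $O_{0,\alpha}(|y|^{-2-\tau})$. After a translation of $x$, (E1) and (E2) give
\begin{equation}\label{parity}
 x-x^*=O_2(|y|^{-\tau}),\qquad\psi-\psi^*=O_1(|y|^{-1-\tau}).
\end{equation}

It follows that the odd part of $|T|^2$ is $O(|y|^{-3-2\tau})$. So the density of $\mu$ with respect to $dy$ has odd part $O(|y|^{-4-\ve})$, and its product with $x$ has integrable even part. The integrals of $x\,d\mu$ over any exhaustion by sets which are symmetric under $y\mapsto-y$ near infinity therefore converge to one and the same limit. The set $\{r<\sigma\}$ differs from the symmetric set $\{|x+x^*|<2\sigma\}$ by a set of volume $O(\sigma^{2-\tau})$, which contributes $o(1)$. Thus the barycenter exists and equals $\lim\frac1m\int_{\{|y|<\sigma\}}x\,d\mu$.

We apply Proposition \ref{balancing} with $z=0$ to the sphere $y=\sigma\omega$. Its configuration has $\|q\|_{C^1}\le C\sigma^{-\tau}$, and $\|q-q^*\|_{C^1}\le C\sigma^{-1-\tau}$ by \eqref{RT} and \eqref{parity}. Hence
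\[
 \sigma^2\Phi(q)=\tfrac12\sigma^2\bigl(\Phi(q)-\Phi(q^*)\bigr)=O(\sigma^{1-2\tau}).
\]
Let $H'$ be the part of $H-2/\sigma$ which is linear in $h$. The difference of $(H-2/\sigma)Ux\,dA$ and $H'y\,dA_e$ is $\sigma^2d\omega$ times a smooth function of $\omega$ and $(h,\sigma\partial h,U-1,(x-y)/\sigma)$. This function vanishes to second order at zero and changes sign under reflection. As for $\Phi$, its integral is therefore $O(\sigma^{1-2\tau})$. The standard variation formula on the sphere $S=\{|y|=\sigma\}$ reads
\[
 2H'=(d\tr h-\diver h)(\omega)-\diver_S\bigl(h(\omega,\cdot)^\top\bigr)-\sigma^{-1}\tr_Sh.
\]
An integration by parts gives $\int_SH'y\,dA_e=-8\pi m\,C_\sigma$. So \eqref{bal} becomes
\[
 \int_{\{|y|<\sigma\}}x\,d\mu=m\,C_\sigma+O(\sigma^{1-2\tau}).\qedhere
\]
\end{proof}

\section{Existence of the center in a suitable chart}\label{sec:charts}

We now only assume that the matter has a finite first moment. By \eqref{U}, the field energy $|T|^2$ can then move the barycenter by $O(\sigma^{2-2\tau})$. By \eqref{charts}, a change of chart can only move the leaves by $o(\sigma^{1/2})$. The two exponents agree at $\tau=\frac34$, and this is indeed the threshold.

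We state the positive result for initial data sets $(M,g,K)$. Their energy density is $\varrho=\frac1{16\pi}(R-|K|^2+(\tr K)^2)$, and their momentum density is $J=\frac1{8\pi}\diver(K-(\tr K)g)$. A surface is an \emph{STCMC-surface} of radius $\sigma$ if $H=(4\sigma^{-2}+(\tr_\Sigma K)^2)^{1/2}$. Suppose that $K=O_1(|y|^{-1-\tau})$, $|J|=O(|y|^{-3-\ve})$ and $m\ne0$. Then such surfaces foliate the end, and every STCMC-surface of the form \eqref{leaves} with large $\sigma$ is a leaf \cite[Thms~6.2, 6.12]{CS}. For $K=0$, this is the CMC-foliation.

\begin{theorem}[Convergence for $\tau>\frac34$]\label{above}
Let $(M,g,y)$ be asymptotically flat of order $\tau\in(\frac34,1)$ with $m\ne0$. Suppose that
\[
 g-\delta=O_\infty(|y|^{-\tau}),\quad K=O_\infty(|y|^{-1-\tau}),\quad|J|=O(|y|^{-3-\ve}),\quad|y|\,\varrho\in L^1.
\]
For every $\tau'\in(\frac12,2\tau-1)$, there is an asymptotically flat chart of order $\tau'$ in which the centers of the STCMC-leaves converge.
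\end{theorem}

\begin{theorem}[Divergence in every chart]\label{below}
For every $\tau\in(\frac12,1)$, there are a complete scalar-flat metric $g=\delta+O_\infty(|y|^{-\tau})$ on $\R^3$ with $m>0$, radii $\sigma_j\to\infty$ and a constant $c>0$ with the following property. In every asymptotically flat chart $y'$ of order $\tau'>2\tau-1$,
\[
 \Bigl|\fint_{\Sigma_{\sigma_j}}y'\,dA\Bigr|\ge c\,\sigma_j^{2-2\tau}\qquad\text{for all large }j.
\]
In particular, if $\tau\le\frac34$, then the CMC-center does not exist in any asymptotically flat chart.
\end{theorem}

By Theorem \ref{barycenter} and \eqref{U}, no faster divergence in harmonic coordinates is possible for a scalar-flat metric of order $\tau$.

\begin{proof}[Proof of Theorem \ref{above}]
By Remark \ref{ends}, we may assume that Section \ref{sec:balancing} applies. We construct the leaves anew in order to control their dependence on $t:=\log\sigma$.

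For $|\xi|\le\frac12$ and small $f\in C^{2,\alpha}(\Sph)$, consider the surface $y=\sigma\xi+\sigma(1+f)\omega$ and put
\[
 \mathcal E(\xi,t,f):=\sigma H-\bigl(4+\sigma^2(\tr_\Sigma K)^2\bigr)^{1/2}\in C^{0,\alpha}(\Sph).
\]
This map is smooth. Together with all its derivatives, it differs by $O(\sigma^{-\tau})$ from the corresponding Euclidean map. The latter is independent of $(\xi,t)$, vanishes at $f=0$, and has linearization $-(\Delta+2)$. For large $t$, the implicit function theorem therefore gives a function $f(\xi,t)$ orthogonal to the $\omega^a$ and a vector $F(\xi,t)\in\R^3$ with
\[
 \mathcal E(\xi,t,f(\xi,t))=F(\xi,t)\cdot\omega.
\]
Moreover, $f$, $F$ and all their derivatives in $(\xi,t)$ are $O(\sigma^{-\tau})$.

We apply Proposition \ref{balancing} to this surface with $z=\sigma\xi$. We have $\Phi(q)=O(\sigma^{-2\tau})$ and $\sigma H-2=F\cdot\omega+O(\sigma^{-2\tau})$, so
\[
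 2\pi\int_\Omega(x-\sigma\xi)\,d\mu=-\frac\pi3\,\sigma^2F+O(\sigma^{2-2\tau}).
\]
Since $R+4|T|^2=16\pi\varrho+O(r^{-2-2\tau})$ and $|y|\varrho\in L^1$, we have $\int_\Omega x\,d\mu=O(\sigma^{2-2\tau})$. With $\mu(\Omega)=m+O(\sigma^{-\ve})$, we obtain
\begin{equation}\label{G}
 G(\xi,t):=\sigma F-6m\,\xi=O\bigl(\sigma^{-\ve}|\xi|+\sigma^{1-2\tau}\bigr).
\end{equation}
Thus $G=O(\sigma^{-\ve})$, while all derivatives of $G$ are $O(\sigma)$. On the sets $\{|\xi|\le\frac12\}\times[t,t+1]$, we use the interpolation inequality
\begin{equation}\label{interpolation}
 \|G\|_{C^k}\le C\,\|G\|_{C^0}^{1-k/N}\,\|G\|_{C^N}^{k/N}
\end{equation}
with large $N$. It shows that all derivatives of $G$ are $O(\sigma^{-\ve/2})$. So $-G/(6m)$ is a contraction in $\xi$ for large $t$. Its fixed point $\xi(t)$ is a zero of $F$. It depends smoothly on $t$, all its derivatives are bounded, and $\xi(t)=O(\sigma^{1-2\tau})$ by \eqref{G}. The corresponding surface is an STCMC-surface of the form \eqref{leaves}, hence it is the leaf of radius $\sigma$.

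Let $\zeta(\sigma)$ be the center of this leaf in the chart $y$. Then $\zeta/\sigma=\xi(t)+O(\sigma^{-\tau})=O(\sigma^{1-2\tau})$, and all $t$-derivatives of $\zeta/\sigma$ are bounded. Using \eqref{interpolation} again, we find $\zeta=O_\infty(\sigma^{1-\tau'})$. Outside a compact set,
\[
 y':=y-\zeta(|y|)
\]
is therefore an asymptotically flat chart of order $\tau'$. On the leaf, $|y|=\sigma+O(\sigma^{1-\tau'})$, and the tangential gradient of $|y|$ is $O(\sigma^{-\tau'})$. So $y'=y-\zeta(\sigma)+O(\sigma^{1-2\tau'})$ on the leaf, and the Euclidean area elements of $y$ and $y'$ agree up to a factor $1+O(\sigma^{-2\tau'})$. For either convention, the center of the leaf in the chart $y'$ is $O(\sigma^{1-2\tau'})$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{below}]
We take the metric from Proposition \ref{packets} and use its notation. Since $\tau>\frac12$, we have $\int|\rho|<\infty$. Put $\sigma_j:=2d_j$. On a fixed relative neighborhood of $\{|y|=\sigma_j\}$, we have $g=w^4\delta$ and $w-1=O_2(\sigma_j^{-1})$. Evaluating the mass on these spheres gives $m=\int\rho=\sum_jE_j>0$.

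Let $z$ be the point in \eqref{leaves} for $\sigma=\sigma_j$. For large $j$, the ball $B_\sigma(z)$ contains $P_1,\dots,P_j$ and meets no other $P_i$. Lemma \ref{newton} applies with $\Lambda=C/\sigma$ and $\gamma=C\sigma^{-\tau}$, and gives
\[
 z\sum_{i\le j}E_i=\sum_{i\le j}\int_{P_i}p\,\rho(p)\,dp+O(\sigma^{1-\tau}).
\]
By \eqref{E}, the first component of the $i$-th integral is at least $\frac{99}{100}E_id_i$. Since $1-\tau<2-2\tau$, we get $|z|\ge2c\,\sigma^{2-2\tau}$ for some $c>0$ and all large $j$.

By \eqref{leaves} and \eqref{charts}, the center of $\Sigma_\sigma$ in the chart $y'$ is $Az+O(\sigma^{1-\min\{\tau,\tau'\}})$ for either convention. The error is $o(\sigma^{2-2\tau})$, because $\min\{\tau,\tau'\}>2\tau-1$. If $\tau\le\frac34$, then every order $\tau'>\frac12$ satisfies this inequality.
\end{proof}

\section{Slower decay}\label{sec:slow}

For $\tau<\frac12$, the drift $\sigma^{2-2\tau}$ would be larger than the radius of the leaves. We show that this can destroy the foliation. Let $\{\Sigma_t\}$ be a foliation of the complement of a compact set in $\R^3$ by spheres which bound an increasing exhaustion. We call it \emph{asymptotically round and concentric} if its leaves have parametrizations $y=\xi_t+\lambda_tX_t(\omega)$ such that $X_t\to\omega$ in $C^1(\Sph)$ and $\limsup|\xi_t|/\lambda_t<1$ as $t\to\infty$. The foliation in Theorem \ref{foliation} is of this kind.

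\begin{theorem}[Non-existence of the foliation]\label{nofoliation}
For every $\tau\in(0,\frac12)$, there is a complete scalar-flat metric $g=\delta+O_\infty(|y|^{-\tau})$ on $\R^3$ which has no asymptotically round and concentric foliation by CMC-spheres.
\end{theorem}
\begin{proof}
Take the metric from Proposition \ref{packets}, and suppose that such a foliation exists. By continuity, for every large $j$ there is a leaf $\Sigma$ which encloses $p_j$ and has Euclidean distance $d_j/10$ from $p_j$. These leaves diverge as $j\to\infty$. Let $\xi$ and $\lambda$ be the center and the radius of $\Sigma$. Since the foliation is concentric, $\lambda$ and the values of $|y|$ on $\Sigma$ are comparable to $d_j$. So $\Sigma$ has distance at least $cd_j$ from all $P_i$, and $B_\lambda(\xi)$ contains exactly $P_1,\dots,P_j$.

By \eqref{E} and $\tau<\frac12$, we have $\sum_{i<j}E_i=o(E_j)$ and $\sum_{i>j}E_i/d_i=o(E_j/d_j)$. Hence $w-1=O_2(E_j/d_j)$ near $\Sigma$, and $E_j/d_j\to0$. The first variation of area along $Y:=y-\xi$ gives
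\[
 \int_\Sigma(2w^4+4w^3\,Y\cdot\partial w)\,dA_e=H\int_\Sigma w^6\,Y\cdot\nu_e\,dA_e,
\]
where $\nu_e$ is the Euclidean normal. Thus $\lambda H\to2$. Lemma \ref{newton} now applies with $\Lambda=CE_j/d_j$ and $\gamma=o(1)$, and yields
\[
 \int_{P_j}(p-\xi)\,\rho(p)\,dp=o(E_jd_j).
\]
By \eqref{E}, this implies $|\xi-p_j|\le d_j/50$ for large $j$. But $\lambda>|\xi|\ge\frac{49}{50}d_j$, so the distance from $p_j$ to $\Sigma$ is at least $\frac{48}{50}d_j-o(d_j)$. This contradicts the choice of $\Sigma$.
\end{proof}

\appendix
\section{Functionals of first order}

We again write $\|\cdot\|$ for the norm of $H^{1/2}(\Sph)$.

\begin{lemma}[Quadratic remainder]\label{taylor}
Let $\mathcal Q$ be a linear space of $C^1$-maps $\Sph\to\R^N$, and let
\[
 \Phi(q)=\int_{\Sph}\bigl(a(\omega,q)+k(\omega,q)\cdot\nabla q\bigr)d\omega,
\]
where $a$ and $k$ are smooth for $|q|\le c_0$. Suppose that the derivative of $\Phi$ at $0$ vanishes on $\mathcal Q$. Then $|\Phi(q)-\Phi(p)|\le C(\|q\|+\|p\|)\|q-p\|$ for all $q,p\in\mathcal Q$ with $C^1$-norm at most $c_0$.
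\end{lemma}
\begin{proof}
Let $\phi:=q-p$ and $q_s:=p+s\phi$. Since $D\Phi(0)\phi=0$, we have
\[
 \frac d{ds}\Phi(q_s)=\int\bigl(a_q(q_s)-a_q(0)\bigr)\phi+\bigl(k_q(q_s)\phi\bigr)\cdot\nabla q_s+\bigl(k(q_s)-k(0)\bigr)\cdot\nabla\phi.
\]
Each of the three terms is bounded by $C\|q_s\|\|\phi\|$. For the first, this is the Cauchy-Schwarz inequality. For the others, we use that $\nabla$ maps $H^{1/2}$ to $H^{-1/2}$, and that multiplication by a function with bounded $C^1$-norm is bounded on $H^{1/2}$. The latter applies to $k_q(q_s)$ and to the first factor in
\[
 k(q_s)-k(0)=\Bigl(\int_0^1k_q(s'q_s)\,ds'\Bigr)q_s.
\]
Integration over $s\in[0,1]$ proves the claim.
\end{proof}

\section{Scalar-flat metrics with distant wave packets}

Here $\partial w$ and $\Delta_\delta$ denote the Euclidean gradient and Laplacian.

\begin{proposition}[Wave packets]\label{packets}
Let $\tau\in(0,1)$. There are constants $d,C,c>0$ and $\eta\in(0,\frac1{100}]$ and a complete scalar-flat metric $g=\delta+O_\infty(|y|^{-\tau})$ on $\R^3$ with the following properties. Put $d_j:=j!\,d$, $p_j:=(d_j,0,0)$ and $P_j:=B_{\eta d_j}(p_j)$ for $j\ge1$. Outside $\bigcup_jP_j$,
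\[
 g=w^4\delta,\qquad w(y)=1+\int\frac{\rho(p)}{2|y-p|}\,dp,
\]
where $\rho$ is a smooth function supported in $\bigcup_jP_j$. The numbers $E_j:=\int_{P_j}\rho$ satisfy
\begin{equation}\label{E}
 c\,d_j^{1-2\tau}\le E_j\le\int_{P_j}|\rho|\le C\,d_j^{1-2\tau},\qquad\Bigl|\int_{P_j}(p-p_j)\,\rho(p)\,dp\Bigr|\le\frac{E_jd_j}{100}.
\end{equation}
\end{proposition}
\begin{proof}
Let $k\ne0$ be a smooth, symmetric, trace-free and divergence-free tensor with compact support in the Euclidean unit ball. One can take the linearized Cotton-York tensor of a suitable compactly supported tensor \cite{Be}. The scalar curvature of $\delta+ak$ is $a^2Q+O(a^3)$ for a function $Q$ with $\int Q=-\frac14\int|\partial k|^2<0$, see \cite{BD}. Put $C_k:=\int|Q|/|\int Q|\ge1$ and $\eta:=1/(200\,C_k)$, and define
\[
 \hat g:=\delta+\sum_jd_j^{-\tau}\,k\Bigl(\frac{y-p_j}{\eta d_j}\Bigr).
\]
Then $\hat g-\delta=O_\infty(|y|^{-\tau})$ and $\hat R=O_\infty(|y|^{-2-2\tau})$, uniformly for large $d$. Both are supported in $\{|y|>d/2\}$.

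Fix $s$ with $\tau<s<\min\{2\tau,1\}$. The operator $\Delta_\delta$ is an isomorphism between the weighted H\"older spaces $C^{2,\alpha}_{-s}(\R^3)$ and $C^{0,\alpha}_{-2-s}(\R^3)$. As $d\to\infty$, the operator $\Delta_{\hat g}-\hat R/8$ converges to it in norm, and $\hat R\to0$ in the target space. For large $d$, we therefore find $w>0$ with $8\Delta_{\hat g}w=\hat Rw$. By Schauder estimates, $w-1=O_\infty(|y|^{-s})$, uniformly in $d$. The metric $g:=w^4\hat g$ is scalar-flat and has the required decay.

The function $\rho:=-\frac1{2\pi}\Delta_\delta w$ is supported in $\bigcup_jP_j$, and $w-1$ is its potential. On $P_j$, we have $(\Delta_{\hat g}-\Delta_\delta)w=O(d_j^{-2-\tau-s})$. Since $s>\tau$, it follows that
\[
 \rho(y)=-\frac{d_j^{-2-2\tau}}{16\pi\eta^2}\Bigl(Q\Bigl(\frac{y-p_j}{\eta d_j}\Bigr)+o(1)\Bigr)\qquad\text{on }P_j,
\]
where $o(1)\to0$ as $d\to\infty$, uniformly in $j$. For large $d$, this gives the first part of \eqref{E} and $\int_{P_j}|\rho|\le2C_kE_j$. The second part follows from the choice of $\eta$.
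\end{proof}

\begin{lemma}[Centers of CMC-spheres between the packets]\label{newton}
Let $g$ be as in Proposition \ref{packets}, and let $\gamma,\Lambda\in(0,\frac1{10})$. Let $\Sigma$ be a CMC-surface parametrized by $y=\xi+\lambda X(\omega)$, where $\|X-\omega\|_{C^1}\le\gamma$ and $|\lambda H-2|\le\gamma$. Suppose that the closed $\gamma\lambda$-neighborhood of $S:=\partial B_\lambda(\xi)$ meets no $P_j$, and that $|w-1|+\lambda|\partial w|+\lambda^2|\partial^2w|\le\Lambda$ on it. Then
\[
 \Bigl|\int_{B_\lambda(\xi)}(p-\xi)\,\rho(p)\,dp\Bigr|\le C\lambda^2\Lambda\,(\Lambda+\gamma).
\]
\end{lemma}
\begin{proof}
The first variation of the area $\int w^4\,dA_e$ under translations, together with $\int_\Sigma\nu_e\,dA_e=0$, gives
\[
 \int_\Sigma\bigl(4w^3\,\partial w-H(w^6-1)\,\nu_e\bigr)dA_e=0.
\]
We linearize in $w-1$ and replace $\Sigma$ by $S$ and $H$ by $2/\lambda$. This yields
\[
 \int_S\Bigl(4\,\partial w-\frac{12}\lambda(w-1)\,\nu_e\Bigr)dA_e=O\bigl(\lambda\Lambda(\Lambda+\gamma)\bigr).
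\]
Let $W(y):=|y-p|^{-1}$. If $p$ lies outside $S$, then the mean value property gives $\int_S\partial W=4\pi\lambda^2\,\partial W(\xi)$ and $\int_SW\nu_e=\frac{4\pi}3\lambda^3\,\partial W(\xi)$. So such points do not contribute to the left hand side. If $p$ lies inside $S$, then Newton's formulas for the potentials of a sphere and of a ball give $\int_S\partial W=0$ and $\int_SW\nu_e=\frac{4\pi}3(p-\xi)$. Hence the left hand side equals $-\frac{8\pi}\lambda\int_{B_\lambda(\xi)}(p-\xi)\rho(p)\,dp$.
\end{proof}

\end{document}
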